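\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\uno}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\bph}{\bar\varphi}
\newcommand{\tU}{\tilde U}
\newcommand{\ttau}{\tilde\tau}
\newcommand{\fpd}{\operatorname{FPdim}}
\newcommand{\lact}{\triangleright}
\newcommand{\ract}{\triangleleft}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lema}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
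\newtheorem{step}{Step}

\begin{document}
\title{Fusion categories of twisted Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A fusion category is attached to each of the twisted Lie types ${}^2A_{2r-1}$, ${}^2D_{r+1}$, ${}^2E_6$ and each odd positive integer. A real quadratic unit takes the place of the order of the finite field. These categories categorify Hecke algebras of types $B_r$ and $F_4$ with unequal irrational parameters. They are obtained by perturbing the tensor product of a graded category with finite quantum dilogarithms. Their Frobenius-Perron dimensions are computed, and they are shown not to be Morita equivalent to braided categories nor, in rank at least three, to quadratic ones.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section*{Introduction}

The purpose of this paper is to construct fusion categories, and hence semisimple quantum groupoids, that behave like the finite groups $SU_{2r}(q)$, $\Omega^-_{2r+2}(q)$ and ${}^2E_6(q)$, except that $q$ is a real quadratic unit.

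\medbreak
Andruskiewitsch and Natale \cite{AN} obtained fusion categories by perturbing one of the two compositions of a finite double groupoid. Their corner functions lead to integer Frobenius-Perron dimensions, and vacant double groupoids lead to group-theoretical categories \cite{MN}. Fusion categories that come neither from finite groups nor from quantum groups have been much harder to find. The main source has been the near-group and Haagerup-Izumi categories \cite{Iz,EG}, which were recently shown to form infinite families \cite{Hu,GSY,RW}. They should be thought of as having Lie rank one.

In higher rank, He and Liu \cite{HL} classified the tensor categories generated by Fibonacci objects, extending the case of two generators \cite{IMP,Li}. These categorify Hecke algebras, and the fusion categories among them are of type $ADE$: the Coxeter exponent $4$ cannot occur. Candidate modular data, obtained by specializing Deligne-Lusztig theory at units of real number fields, are introduced in \cite{MD}. We know of no earlier construction of fusion categories for the Hecke algebras of type $B_r$ or $F_4$ with both parameters irrational.

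\medbreak
Our main result, Theorem \ref{main}, gives such a construction. Let $N$ be odd and $q=\frac14(N+\sqrt{N^2+4})^2$. To each root system of type $B_r$, $C_r$ or $F_4$ we attach a pseudo-unitary fusion category with a `Bruhat decomposition' indexed by the Weyl group. Its Grothendieck algebra has as a direct factor the Hecke algebra with parameter $q$ on long roots and $q^2$ on short roots. Its Drinfeld center is a modular category containing simple objects whose dimensions are the degrees of the unipotent principal series characters of ${}^2D_{r+1}(q)$, ${}^2A_{2r-1}(q)$ or ${}^2E_6(q)$, respectively.

\medbreak
The proof has two parts. The first is a general method, Theorem \ref{glue}, for perturbing the tensor product of a category graded by a Weyl group. It categorifies the classical construction of Hecke algebras by commuting left and right operators. The commutation isomorphisms form a connection in the sense of Ocneanu, and we reduce its flatness to explicit identities in rank at most two. The calculus involved was suggested by Legendrian weaves \cite{CZ} and by the Montesinos moves for branched covers.

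The second part is a hexagon identity that ties together the finite quantum dilogarithms of the units $q$ and $q^2$, Proposition \ref{polygons}. It is a finite form of the cluster identity of type $B_2$, and rests on a twisted analogue of Barnes' first lemma; compare \cite{HP} for finite fields. The identities involving a single unit are, up to normalization, those of Radchenko and Wheeler \cite{RW}. We reprove them, since the twisted case needs the same argument. The conversion of finite sums into contour integrals is also used in \cite{GSY}.

We do not treat the split non-simply laced types, the Weyl group of type $\mathsf G_2$, or odd unitary groups. We do not prove unitarity, nor compute the full modular data of the centers.

\medbreak
Section \ref{s1} contains the dilogarithm identities, and Section \ref{s2} the general construction. The two are combined in Section \ref{s3}. The golden ratio case is spelled out in Section \ref{s4}.

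\bigbreak\noindent{\bf Conventions.} We work over $\CC$ and use \cite{ENO} for fusion categories. Tensor products of objects are written by juxtaposition, and morphisms are composed from right to left. We put $\ee(z)=e^{2\pi iz}$, and $[P]$ is $1$ or $0$ according to whether $P$ holds or not. Throughout,
$$N\ge1\text{ is odd},\qquad \eta=\tfrac12\big(N+\sqrt{N^2+4}\big),\qquad q=\eta^2=N\eta+1,\qquad \Oc=\Z+\Z\eta .$$

\section{Finite quantum dilogarithms}\label{s1}

\subsection{Definition}

Faddeev's function $\mathsf F$ is meromorphic on $\CC$ and satisfies
$$\mathsf F(z)=(1-\ee(z))\,\mathsf F(z+\eta)=(1-\ee(z/\eta))\,\mathsf F(z+1).$$
It tends to $1$ exponentially in closed subsectors of the upper half-plane. Its zeros and poles lie in $\Oc$, and $0$ is a simple zero. The product $\mathsf F(z)\mathsf F(1+\eta-z)$ is the exponential of a quadratic polynomial. See \cite{FKV}.

For $\eps\in\{\eta,\eta^2,\eta^4\}$ let
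$$\X_\eps=\{(u,\tilde u)\in(\CC/\Z)^2:\ u-\eps\tilde u\in\Oc\}.$$
This is a complex Lie group with identity component $\{(z,z/\eps)\}\simeq\CC$ and $c=[\Oc:\Z+\Z\eps]$ components. We write $U=\ee(u)$, $\tU=\ee(\tilde u)$, $\tau=(\eta,0)$, $\ttau=(0,\eta)$ and $\Delta=\tau+\ttau$. The group $\X_\eta$ is connected; put $\psi(z,z/\eta)=\mathsf F(z)$. Define functions on $\X_{\eta^2}$ and $\X_{\eta^4}$ by
\begin{equation}\label{defPhi}
\Phi_1(u,\tilde u)=\psi(u,v)/\psi(v,\tilde u),\qquad \Phi_2(u,\tilde u)=\Phi_1(u,v)\,\Phi_1(v,\tilde u).
\end{equation}
Here $v$ is any point for which the right side makes sense. It is unique up to $\Z\eta$, and the functional equations show that the choice does not matter.

Now let $(\eps,\Phi)$ be $(\eta^2,\Phi_1)$ or $(\eta^4,\Phi_2)$, and put $\nu=\sqrt\eps$, $\delta=\nu-\nu^{-1}$. Let $\zeta:\X_\eps\to\CC$ be the homomorphism extending $z$. Then $\zeta(\tau)=\eps/c$ and $\zeta(\ttau)=-1/c$. The points with $\zeta$ real, called \emph{real}, form a group $\mathbb R\times\Z/c$ in which $\Z\tau+\Z\ttau$ is dense. So a meromorphic function that is invariant under $\tau$ and $\ttau$ near a half-line of real points is constant.

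By \eqref{defPhi}, $\Phi\to1$ in the upper sectors, $\Phi(0)=\nu$, and
\begin{equation}\label{feq}
\Phi(x)=(1-U)\,\Phi(x+\tau),\qquad \Phi(x+\ttau)=(1-\tU)\,\Phi(x).
\end{equation}
Hence $\Phi$ has order $[j\ge1]-[i\ge1]$ at $i\tau+j\ttau$; it has no other zeros or poles. The function $\Theta(x)=\Phi(x)\Phi(\Delta-x)$ is holomorphic without zeros, and $\Theta(0)=1$ by \eqref{defPhi}. By \eqref{feq}, $\Theta(x+\tau)=-U^{-1}\Theta(x)$ and $\Theta(x+\ttau)=-\tU\Theta(x)$. By density, $\langle x,y\rangle=\Theta(x+y)/\Theta(x)\Theta(y)$ is a bicharacter, with
$$\langle x,\tau\rangle=U^{-1},\qquad\langle x,\ttau\rangle=\tU .$$
Up to a root of unity it equals $\ee(-c\,\zeta(x)\zeta(y)/\eps)$. It is a perfect pairing on the real points, because $U$ and $\tU$ separate points.

The \emph{diagonal} points $u=\tilde u$ form the annihilator of $\Delta$. Thus $\Theta$ induces a nondegenerate quadratic form $Q$ on
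$$G=\{u=\tilde u\}/\Z\Delta=(\eps-1)^{-1}\Oc/\Oc,\qquad |G|=\delta^2 .$$
On the diagonal $\Phi$ is $\Delta$-periodic, with one exception: $\Phi(j\Delta)$ is $\nu$ for $j\le0$ and $\nu^{-1}$ for $j\ge1$. Define $\ph=\Phi$ and $\bph=1/\Phi$ on $G\setminus0$, and $\ph(0)=\bph(0)=\nu$. Then $\bph(x)=\ph(-x)/Q(x)$ for all $x\in G$. When needed, a subscript $1$ or $2$ indicates the choice of $\eps$.

\begin{lema}\label{arith}
(i) $\ph(\eta x)=\bph(x)$ and $Q(\eta x)=Q(x)^{-1}$.

(ii) $G_1\simeq\widehat{\Z/N}\times\Z/N$, with $Q_1(\chi,j)=\chi(j)$.

(iii) $G_2=G_1\oplus G'$, where $G'=(q+1)^{-1}\Oc/\Oc$ has order $N^2+4$. Let $Q'=Q_2|_{G'}$. For $x\in G_1$, $\xi\in G'$ and $\hat\xi=(\xi,-\xi)\in\X_{q}$,
\begin{gather*}
\ph_2(x+\xi)=\ph_2(x-\xi)=\Phi_1(x+\hat\xi)\Phi_1(x-\hat\xi)\quad(\xi\ne0),\qquad \ph_2(x)=\ph_1(x)^2,\\
Q_2(x+\xi)=Q_1(x)^2Q'(\xi),\qquad Q'(\xi)=\Theta_1(\hat\xi)\Theta_1(-\hat\xi).
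\end{gather*}
\end{lema}

\begin{proof}
At a nonzero diagonal point $u$, \eqref{defPhi} is an alternating product of values of $\psi$ along the cycle $u,\eta^{-1}u,\eta^{-2}u,\dots$. Shifting the cycle by one step inverts it. This gives (i). We have $G_1=N^{-1}\Oc/\Oc$, and $\eta$ acts on it as an involution with two cyclic eigenspaces of order $N$. They are isotropic by (i), whence (ii). For (iii), note that $N^2$ and $N^2+4$ are coprime, and take $v=x-\xi$ in \eqref{defPhi}.
\end{proof}

\subsection{Summation formulas}

For real points $y$, $a_i$, $b_j$ consider
$$H(x)=\langle x,y\rangle\prod_i\Phi(x+a_i)\Big/\prod_j\Phi(x+b_j).$$
Put $A(X)=\prod(1-U(a_i)X)$ and $B(X)=U(y)^{-1}\prod(1-U(b_j)X)$, and define $\tilde A,\tilde B$ in the same way with $\tU$. Then
\begin{equation}\label{shift}
H(x+\tau)=H(x)B(U)/A(U),\qquad H(x+\ttau)=H(x)\tilde A(\tU)/\tilde B(\tU).
\end{equation}
Let $\mathcal N=\Z_{\ge0}\tau-\Z_{\ge0}\ttau$. The poles of $V=H/A(U)\tilde B(\tU)$ lie in the sets $-a_i+\mathcal N$ and $-b_j-\mathcal N$. Assume that $a_i-b_j\notin\mathcal N$. Let $C$ consist of one path in each component, going from $e^{-3\pi i/4}\infty$ to $i\infty$, with the first sets on its right and the second on its left. At the lower end $\Phi\sim\Theta$, and $1/\Theta$ decays like a Gaussian. For a polynomial $P$ put
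$$I[P]=\int_CV(x)P(U,\tU)\,d\zeta .$$

\begin{lema}\label{residue}
Assume that $A=\tilde A$, $B=\tilde B$, and that $HU/(U-\tU)$ decays at both ends of $C$. Assume that each $a_i$, $b_j$ is either diagonal or has both coordinates outside $(\eps-1)^{-1}\Oc$, and that $a_i-b_j\in\Z\Delta$ only if it is a negative multiple of $\Delta$. Regard $H$ as a function on $G$, reading $\Phi$ as $\ph$ and $1/\Phi$ as $\bph$ at diagonal points. Then
$$\sum_{x\in G}H(x)=(1-\eps^{-1})\;I\Big[U\,\frac{B(U)A(\tU)-A(U)B(\tU)}{U-\tU}\Big].$$
\end{lema}

\begin{proof}
Choose $C$ off the diagonal. By \eqref{shift}, the integral equals $\int_{C+\Delta}-\int_C$ of $HU/(U-\tU)\,d\zeta$. No pole of $H$ lies between the two contours. At a diagonal point, $U/(U-\tU)$ has residue $1/2\pi i(1-\eps^{-1})$. Along an orbit of $\Z\Delta$, the function $H$ is constant except for jumps just after the points $-a_i$ and $-b_j$. The former lie to the right of $C$ and the latter to the left. So the sum of residues over the orbit telescopes to the value of $H$ after all the $-b_j$ and not after any $-a_i$. This is the prescribed value.
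\end{proof}

\begin{prop}\label{fourier}
$\sum_{g\in G}\bph(g)\langle g,y\rangle=\delta\ph(y)$ for all $y\in G$, and $\sum_gQ(g)^{\pm1}=\delta$.
\end{prop}

\begin{proof}
For $\zeta(y)<0$ let $J(y)=\int_C\langle x,y\rangle\,d\zeta/\Phi(x+\ttau)$. Shifting $C$ by $\tau$ and by $-\ttau$ gives
$$J(y-\tau)=(1-U(y))J(y),\qquad J(y+\ttau)=(1-\tU(y))J(y).$$
So $J(y)$ is a constant multiple of $\Phi(y+\tau)$. As $y\to0$, the upper ends of $C$ give $J(y)\sim\eps/2\pi i\zeta(y)$, while $\Phi(y+\tau)\sim-\nu/2\pi i\zeta(y)$. Hence $J(y)=-\nu\Phi(y+\tau)$. For diagonal $y$ with $\zeta(y)\le0$, Lemma \ref{residue} gives the sum as $-(1-\eps^{-1})J(y-\tau)=\delta\Phi(y)$.

Consequently $\ph$ is fixed by the operator $h\mapsto\delta^{-1}\sum_gh(g)Q(g)^{-1}\langle g,\cdot\rangle^{-1}$. The cube of this operator is the scalar $\delta^{-1}\sum Q^{-1}$, which must then be $1$.
\end{proof}

\begin{prop}\label{barnes}
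Let $y=0$, with two points $b_1,b_2$ and either one or two points $a_i$. In the second case put $d=a_1+a_2-b_1-b_2$ and assume $\zeta(d)>0$; in the first, omit $\Phi(d)$ below. Under the hypotheses of Lemma \ref{residue},
$$\sum_{x\in G}H(x)=\delta\nu+\delta\,\frac{U(b_1)}{\tU(b_1)}\,\frac{\prod_{i,j}\Phi(a_i-b_j)}{\Theta(b_1-b_2)\,\Phi(d)} .$$
\end{prop}

\begin{proof}
At first we do not assume $A=\tilde A$, $B=\tilde B$. Put $\alpha_i=U(a_i)$, $\beta_j=U(b_j)$, with $\alpha_2=0$ in the first case. All the integrals below converge. The function $M=VA(U)$ satisfies $M(x+\tau)=VB(U)$. It has no poles between $C$ and $C+\tau$, and tends to $1$ at the upper ends, where these contours are at total distance $\eps$. Therefore
\begin{equation}\label{rel}
I[B(U)-A(U)]=\eps,\qquad I[(B(U)-A(U))\,\tU]=0 .
\end{equation}
In the same way $I[U(\tilde B(\tU)-\tilde A(\tU))]=0$. Write $A(X)-B(X)=\rho X(X-X_0)$, where $\rho=\alpha_1\alpha_2-\beta_1\beta_2$, and let $J=I[U\tU]$. Then $I[U^2\tU]=X_0J$, and
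$$1-\alpha_iX_0=-(\alpha_i-\beta_1)(\alpha_i-\beta_2)/\rho .$$
Replacing $a_i$ by $a_i-\tau$ multiplies $V$ by $1-\alpha_iU$. So it multiplies $J$ by
$$1-\alpha_iX_0=\frac{(1-\alpha_i/\beta_1)(1-\alpha_i/\beta_2)}{1-\alpha_1\alpha_2/\beta_1\beta_2}.$$
Replacing $a_i$ by $a_i+\ttau$ multiplies $J$ by the same expression with $\tU$ in place of $U$. By \eqref{feq}, the quotient of the two sides of
\begin{equation}\label{J}
J=\frac{\nu\prod_{i,j}\Phi(a_i-b_j+\tau)}{\beta_2\,\tU(b_1)\,\Theta(b_1-b_2)\,\Phi(d+\tau)}
\end{equation}
is thus independent of the $a_i$. Let $a_1\to b_1$, the other points being generic. The contour is pinched between $-a_1$ and $-b_1$, and the residue at $-a_1$ gives
$$J\sim\frac{\eps}{2\pi i\,\zeta(a_1-b_1)}\cdot\frac{\Phi(a_2-b_1+\tau)}{\beta_1\tU(b_1)\,\Phi(b_2-b_1+\ttau)},$$
the factor with $a_2$ being absent in the first case. The right side of \eqref{J} has the same behaviour, because $\Phi(b_1-b_2+\tau)\Phi(b_2-b_1+\ttau)=-(\beta_2/\beta_1)\Theta(b_1-b_2)$. This proves \eqref{J}.

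The fraction in Lemma \ref{residue} has degree at most one in each variable. It equals $(B(U)-A(U))/U$ at $\tU=0$, and $-\rho A(X_0)\tU$ at $U=X_0$. By \eqref{rel}, the integral there is $\eps-\rho A(X_0)J$. Finally
$$-\rho A(X_0)=\beta_1\beta_2\,\frac{\prod_{i,j}(1-\alpha_i/\beta_j)}{1-\alpha_1\alpha_2/\beta_1\beta_2},$$
and the result follows from \eqref{J} and \eqref{feq}.
\end{proof}

For a function $p$ on $G$ put
\begin{gather*}
S(t,t')=\delta^{-1}\sum_gp(g)\bph(g-t)\bph(g-t')-\nu,\\
S(t)=\delta^{-1}\sum_gp(g)\bph(g-t)-\nu,\qquad S=\delta^{-1}\sum_gp(g)-\nu .
\end{gather*}

\begin{cor}\label{sums}
(i) If $p=\ph$, then $S(t,t')=\ph(t)\ph(t')/Q(t-t')$, $S(t)=\delta[t=0]$ and $S=0$.

(ii) Let $\eps=q$, $\xi\in G'$, $p(g)=\ph_2(g+\xi)$ and $\omega=Q'(\xi)$. Then
$$S(t,t')=\frac{p(t)p(t')\bph(t+t')}{Q(t-t')}+\delta(1-\nu^4)[\xi=t=t'=0],\qquad S(t)=\frac{\omega\,p(t)}{Q(t)^2},\qquad S=\omega^2 .$$
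\end{cor}

\begin{proof}
(i) The first formula is Proposition \ref{barnes} with $a_1=0$. The others follow from Proposition \ref{fourier}, by Fourier inversion and by taking the Fourier transform of $\ph\bph=1+\delta\nu[\,\cdot=0]$.

(ii) Apply Proposition \ref{barnes} with $a_1=\hat\xi$, $a_2=-\hat\xi$, where $\hat0=0$, and with $b_1,b_2$ representing $-t,-t'$. Suitable representatives exist unless $\xi=t=t'=0$. In that case the sum is $\delta^2-1+\nu^4$, as claimed.

Next take the single point $a_1=0$, and $b_1=t+\hat\xi$, $b_2=t-\hat\xi$. From $\Theta(-\hat\xi)=\Theta(\hat\xi+\Delta)$ and $\langle\hat\xi,\hat\xi\rangle=\omega$ we get $\Theta(2\hat\xi)=\omega^2U(\hat\xi)/\tU(\hat\xi)$. Hence
$$\textstyle\sum_g\ph(g)\bph_2(g+t+\xi)=\delta\nu+\delta\omega^{-2}\ph_2(-t-\xi).$$
Multiplying $g,t,\xi$ by $\eta$ gives $S(t)=\omega^2\bph_2(-t-\xi)=\omega p(t)Q(t)^{-2}$.

Finally let $P(\xi)=\sum_gp(g)$. Summing the last identity over $t$ gives $\nu P(\xi)=\omega^2P(\eta\xi)+\delta^2\nu$. Likewise $\nu P(\eta\xi)=\omega^{-2}P(\xi)+\delta^2\nu$. Hence $P(\xi)=\delta(\omega^2+\nu)$.
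\end{proof}

\subsection{The pentagon and the hexagon}\label{model}

By a \emph{charge} $x$ on an object we mean a representation $g\mapsto\langle g,x\rangle$ of $G$ on it. Then $F(x)$ is defined for each function $F$ on $G$. On the space $\mathcal V$ of functions on $G$ consider the charges
$$\langle g,x\rangle h(t)=h(t+g),\qquad\langle g,y\rangle h(t)=\langle g,t\rangle h(t),\qquad z_j=Q(y)^{-j}\,x\,Q(y)^j .$$
The first two are characterized by
\begin{equation}\label{heis}
\langle g,x\rangle\langle g',y\rangle=\langle g,g'\rangle\,\langle g',y\rangle\langle g,x\rangle .
\end{equation}
Define vectors $\cup_y=[t=0]$, $\cup_x=\delta^{-1}$, $\cup_{z_j}=Q(y)^{-j}\cup_x$. Define covectors $\cap_yh=h(0)$, $\cap_xh=\delta^{-1}\sum h$, $\cap_{z_j}=\cap_xQ(y)^j$. For each of these charges $z$, put
\begin{equation}\label{fmat}
f_z=\begin{pmatrix}-\nu&\cap_z\\(1-\nu^2)\cup_z&\ph(z)\end{pmatrix}\in\operatorname{End}(\CC\oplus\mathcal V).
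\end{equation}
Its inverse is obtained on replacing $\ph$ by $\bph$. We work on $\ell\oplus\ell'\oplus\mathcal V$, where $\ell,\ell'$ are two lines. A superscript shows which line is used, and $\pi$ interchanges them.

In the situation of Corollary \ref{sums} (ii), we also define an operator $f^p_z$. If $\xi=0$, it is \eqref{fmat} on $\ell'\oplus\mathcal V$ with $p,\nu^2$ in place of $\ph,\nu$. If $\xi\neq0$, then $\ell'$ is omitted and $f_z^p=p(z)$. Let $D$ act by $\omega$ on $\ell$ and trivially on the other summands.

\begin{prop}\label{polygons}
(i) $f_x^{\ell}f_y^{\ell'}=\pi\,f_y^{\ell}f_{z_1}^{\ell'}f_x^{\ell}$.

(ii) $f_x^\ell f_y^p=f^p_y\,Df^\ell_{z_2}D\,f^p_{z_1}f_x^\ell$.
\end{prop}

\begin{proof}
The functions $h_{t'}(t)=Q(t-t')^{-1}$ form a basis of $\mathcal V$, and $z_1=t'$ on $h_{t'}$. Proposition \ref{fourier} gives
\begin{gather*}
\ph(x)h(t)=\delta^{-1}\sum_g\bph(g-t)h(g),\qquad\bph(x)h_{t'}(t)=\bph(t-t'),\qquad\ph(z_2)h_{t'}(t)=\frac{\bph(t+t')}{Q(t-t')},\\
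\cap_xh_{t'}=1,\qquad\cap_{z_1}h_{t'}=\delta[t'=0],\qquad\cap_{z_2}h_{t'}=Q(t')^{-2}.
\end{gather*}
Multiply both identities on the right by $(f_x^\ell)^{-1}$. Put $(p,\nu_p)=(\ph,\nu)$ in (i) and $\nu_p=\nu^2$ in (ii), and let $k_p=1-\nu_p^2$. Note that $1-\nu^2=-\delta\nu$. The table lists all the entries, with input $h_{t'}$ and output evaluated at $t$.
$$\renewcommand{\arraystretch}{1.45}
\begin{array}{c|c|c|c}
&\text{left side}&\text{right side of (i)}&\text{right side of (ii)}\\\hline
\mathcal V\to\mathcal V&S(t,t')&\frac{\ph(t)\ph(t')}{Q(t-t')}&\frac{p(t)p(t')\bph(t+t')}{Q(t-t')}+\delta k_p[\xi=t=t'=0]\\
\ell\to\mathcal V&-\nu S(t)&-\nu\delta[t=0]&-\nu\omega p(t)Q(t)^{-2}\\
\mathcal V\to\ell&S(t')&\delta[t'=0]&\omega p(t')Q(t')^{-2}\\
\ell\to\ell&-\nu S&0&-\nu\omega^2\\\hline
\ell'\to\mathcal V&\frac{k_p}\delta\bph(-t)&\frac{k_p}\delta\frac{\ph(t)}{Q(t)}&\frac{k_p}\delta\big(\frac{p(t)\bph(t)}{Q(t)}-\delta\nu^2[t=0]\big)\\
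\mathcal V\to\ell'&\bph(-t')&\frac{\ph(t')}{Q(t')}&\frac{p(t')\bph(t')}{Q(t')}-\delta\nu^2[t'=0]\\
\ell'\to\ell'&-\nu_p&k_p/\delta&\nu^4+k_p\nu/\delta\\
\ell\to\ell'&-\nu&-\nu&-\nu\\
\ell'\to\ell&k_p/\delta&-\nu&k_p/\delta
\end{array}$$
The first four rows agree by Corollary \ref{sums}. In (ii) the remaining rows occur only for $\xi=0$, when $p=\ph^2$. They agree because $\bph(-t)=\ph(t)/Q(t)$ and $\nu^2-\delta\nu=1$.
\end{proof}

\section{Construction of fusion categories from perturbation data}\label{s2}

\subsection{Perturbation data}\label{data}

Let $R$ be a root system with no component of type $\mathsf G_2$. Let $W$ be its Weyl group, with simple reflections $s$ and simple roots $\alpha_s$. Let $\D=\bigoplus_{w\in W}\D_w$ be a strict fusion category with a faithful grading. Suppose given
\begin{itemize}
\item nonzero objects $K_\alpha=K_{-\alpha}\in\D_{s_\alpha}$, for $\alpha\in R$;
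\item isomorphisms $e_X:XK_\alpha\to K_{w\alpha}X$, natural in $X\in\D_w$, with $e_{XY}=(e_X\otimes1)(1\otimes e_Y)$;
\item automorphisms $f_\alpha$ of $\uno\oplus K_\alpha K_\alpha$ that are \emph{invariant}, that is, $e_X$ carries $1_X\otimes f_\alpha$ to $f_{w\alpha}\otimes1_X$.
\end{itemize}
Put $K_s=K_{\alpha_s}$ and $\sigma=e_{K_\alpha}:K_\alpha K_\beta\to K_{s_\alpha\beta}K_\alpha$. On a word in the $K$'s, $\sigma_i$ acts at the positions $i,i+1$. The $\sigma_i$ satisfy the braid relations. When they are composed with some $f_\alpha$, they act as the identity on the shorter summand, unless stated otherwise.

Consider two simple reflections whose product has order $m$. Number the positive roots of their root system $\alpha_1,\dots,\alpha_m$ by angle, and put $\alpha_{j+m}=-\alpha_j$. Then $s_{\alpha_i}\alpha_j=\alpha_{2i+m-j}$. We write, for instance, $134$ for $K_{\alpha_1}K_{\alpha_3}K_{\alpha_4}$. If $i,j,l$ are consecutive, in either order, we put
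$$f_{ijl}=\sigma_2^{-1}(f_{\alpha_i}\otimes1)\sigma_2\in\operatorname{Aut}(j\oplus ijl),$$
and we define $f^-_{ijl}$ in the same way with $f_{-\alpha_i}$. The \emph{mirror image}, indicated by a prime, is the substitution $j\mapsto m+1-j$. For $m=4$ put $\vartheta=\sigma_1^{-1}\sigma_2\sigma_1$, and let
$$\mu=\sigma\oplus\sigma\oplus\sigma_3\sigma_2\sigma_1:\ 13\oplus24\oplus1234\longrightarrow31\oplus42\oplus4321 .$$
On these sums $f_{ijl}$ acts on the letters $i,j,l$. Invariance gives $\mu f_{234}=f_{432}\mu$.

\begin{definition}\label{def}
We call $(K,e,f)$ a \emph{perturbation datum} if the following hold.
\begin{enumerate}
\item[(D1)] The component $\uno\to\uno$ of $f_\alpha$ is nonzero, and $f_{-\alpha}\sigma^{-1}f_\alpha=1$.
\item[(D2)] On $\ell\oplus\ell'\oplus K_\alpha K_\alpha K_\alpha$, where $\ell,\ell'$ are two copies of $K_\alpha$ interchanged by $\pi$,
$$(f_\alpha\otimes1)^\ell(1\otimes f_{-\alpha})^{\ell'}=\pi\,(1\otimes f_{-\alpha})^\ell\big(\sigma_2^{-1}(f_\alpha\otimes1)\sigma_2\big)^{\ell'}(f_\alpha\otimes1)^\ell .$$
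\item[(D3)] $\sigma^m=1$ on $K_sK_t$, for distinct simple reflections $s,t$ with $st$ of order $m$.
\item[(D4)] If $m=4$, then $f_{321}\vartheta=\vartheta f^-_{123}$, $f_{234}\vartheta=\vartheta f^-_{432}$, and
$$f_{234}f_{123}=f_{123}\,\mu'f_{432}^{-1}f_{321}^{-1}\mu\,f_{234}.$$
\end{enumerate}
\end{definition}

Condition (D3) passes to $W$-conjugate pairs. For $m=3$, the braid $J=\sigma_2\sigma_1^2\sigma_2$ commutes with $\sigma_1$. On the word $332$ it passes the last letter around the first two, so it carries $f_{\alpha_3}\otimes1$ to $f_{-\alpha_1}\otimes1$. If $\sigma^3$ is a scalar $\kappa$ on pairs of distinct letters, then on the word $123$
\begin{equation}\label{braids}
J\sigma_2^2\sigma_1=\sigma_2\sigma_1^2\sigma_2^3\sigma_1=\kappa^2\sigma_2,\qquad\sigma_1J\sigma_2\sigma_1^{-1}\sigma_2^{-1}=J\sigma_2^{-1}\sigma_1=\kappa\sigma_2 .
\end{equation}

\subsection{The perturbed tensor product}

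\begin{theorem}\label{glue}
A perturbation datum determines a fusion category $(\C,*)$ whose underlying abelian category is $\D$. For $Y\in\D_w$ we have $X*Y\simeq XY$ if $X\in\D_1$, while for $X\in\D_s$
$$X*Y\simeq\begin{cases}XY&\text{if } sw>w,\\XY\oplus XK_sY&\text{if } sw<w.\end{cases}$$
For simple $X\in\D_s$, the dual is the same as in $\D$. The squared norm is $|X|^2_\C=|X|^2_\D/f_0^2$, where $f_0$ is the component $\uno\to\uno$ of $f_{\alpha_s}$.
\end{theorem}

\begin{proof}
We realize $\C$ as a category of endofunctors of $\D$.

\begin{step}Commuting left and right actions.\end{step}

Fix simple reflections $s,u$, possibly equal. Let $X,X'\in\D_1\oplus\D_s$, $Y\in\D_w$ and $Z,Z'\in\D_1\oplus\D_u$ be homogeneous. An object of degree $w$ is \emph{odd} on the left if $sw<w$, and on the right if $wu<w$. Put $X\lact Y=X(\uno\oplus K_s)Y$ if both factors are odd on the left, and $X\lact Y=XY$ otherwise. Define $Y\ract Z$ symmetrically, with $K_u$.

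We define associativity isomorphisms for the triples $(X,X',Y)$, $(X,Y,Z)$ and $(Y,Z,Z')$. Using $e$, move the $K$'s, keeping their order, until they stand just after the first factor. Suppose that the three objects are odd and, for $(X,Y,Z)$, that $sw=wu$. Then both bracketings contain the factor $\uno\oplus K\oplus KK$. We apply the identity on $K$, and on $\uno\oplus KK$ we apply $f_{\alpha_s}$, or $f_{\alpha_u}$ for the last triple. In all other cases the two bracketings have become equal, and we take the identity.

We claim that the pentagons for $(X,X',Y,Z)$ and $(X,Y,Z,Z')$ commute. If $sw\ne wu$, the action on one side does not change parities on the other side, and both paths are the same single associator.

If $sw=wu$, then $w\alpha_u=\pm\alpha_s$ according to the parity of $Y$. After moving the $K$'s as above, invariance shows that the pentagon depends only on the four parities. If some object is even, both paths reduce to the same single $f$, or to the identity. If all are odd, label each summand by the set of gaps containing a $K$. The five bracketings have the following nonempty labels:
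$$\begin{array}{ccccc}((12)3)4&(1(23))4&1((23)4)&1(2(34))&(12)(34)\\
1,3,12,123&2,3,12,123&1,2,23,123&1,3,23,123&1,3,13,123.\end{array}$$
On labels of even size the long path is $f_{-\alpha}\sigma^{-1}f_\alpha$ and the short path is the identity; they agree by (D1). On labels of odd size the two paths are the two sides of (D2), with $\ell$ labelled $3$ and $\ell'$ labelled $1$. This proves the claim.

Let $\mathcal M$ be the monoidal category of linear endofunctors $L$ of $\D$ endowed with natural isomorphisms $\gamma:L(Y)\ract Z\to L(Y\ract Z)$, for every $u$. We require these to agree for $Z\in\D_1$, and to satisfy the module functor axiom for each $u$ separately. Morphisms are natural transformations commuting with $\gamma$. By the claim, $L_X=X\lact-$ lies in $\mathcal M$, and $L_XL_{X'}\simeq L_{X\lact X'}$ in $\mathcal M$. The functor $\operatorname{ev}:L\mapsto L(\uno)$ is \emph{faithful}, because every simple object of $\D$ is a summand of some $\uno\ract Z_1\ract\dots\ract Z_n$.

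\begin{step}A normal form.\end{step}

Let $w=s_n\cdots s_1$ be reduced, let $\lambda_i=s_1\cdots s_{i-1}\alpha_{s_i}$, and take nonzero $X_i\in\D_{s_i}$ and $Y\in\D_v$. In $L_{X_n}\cdots L_{X_1}(Y)$ move the $K$'s until they stand just before $Y$. We obtain
$$X_n\cdots X_1\,\Omega_\lambda(v)\,Y,$$
where $\Omega_\lambda(v)$ is a sum of words in the $K_{\lambda_i}$ with decreasing indices. The letter $K_{\lambda_i}$ may be put in front of a word $P$ of degree $p$ exactly when $(pv)^{-1}\lambda_i<0$.

Let $Z\in\D_u$ and $\beta=v\alpha_u$. The operation $\ract Z$ may append a letter $K_\beta$ to a word of degree $p$, namely when $wp\beta<0$. By invariance, $\gamma$ is the identity on $X_n\cdots X_1$ and on $YZ$. On the words it is the composite, for $i=n,\dots,1$ in this order, of the following \emph{cells}. Here $P$ is the part of the word with indices less than $i$, $p$ is its degree, and $K=K_{\lambda_i}$.
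\begin{enumerate}
\item[(a)] If $p\beta\ne\pm\lambda_i$, the cell is the identity.
\item[(b)] If $p\beta=\lambda_i$, it is $1\oplus e_P:P\oplus PK_\beta\to P\oplus KP$.
\item[(c)] If $p\beta=-\lambda_i$, it is $e_P^{-1}:KP\to PK_\beta$, together with $f_{\lambda_i}$ on $P\oplus KPK_\beta\simeq(\uno\oplus KK)P$.
\end{enumerate}
The same formulas therefore define an object $L^\lambda_X=X\,\Omega_\lambda(\cdot)\,(-)$ of $\mathcal M$ for every $X\in\D_w$, with $\operatorname{ev}L^\lambda_X=X$. Since $\operatorname{ev}$ is faithful, $X\mapsto L_X^\lambda$ is fully faithful.

\begin{step}The identity in rank two.\end{step}

Fix two simple reflections generating a dihedral group $W'$. The two reduced words of its longest element give $\lambda=(\alpha_1,\dots,\alpha_m)$ and its mirror image $\lambda'$. Start at $Y=\uno$ and apply $\gamma$ along a reduced word $\mathbf u$ of $v\in W'$. We get an isomorphism $\Xi_{\lambda,\mathbf u}$ onto $\Omega_\lambda(v)$, whose source is the same for $\lambda$ and $\lambda'$. We claim that
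$$\theta_v=\Xi_{\lambda',\mathbf u}\,\Xi_{\lambda,\mathbf u}^{-1}$$
does not depend on $\mathbf u$. Only the longest element has two reduced words. Let $\mathbf u$ be the one with $\beta=\alpha_1,\dots,\alpha_m$ in turn, and put $\Xi_1=\Xi_{\lambda,\mathbf u}$, $\Xi_2=\Xi_{\lambda',\mathbf u}$. The claim is
\begin{equation}\label{flat}
\Xi_2=\Xi_1'\,(\Xi_2')^{-1}\,\Xi_1,
\end{equation}
an identity which is equivalent to its mirror image.

Rules (a)--(c) give the following table. Words that are not mentioned are fixed.
$$\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|l|l}
m&\text{source}&\Xi_1\text{ and its target}&\Xi_2\text{ and its target}\\\hline
2&12&\sigma;\ 21&1;\ 12\\\hline
3&12&\sigma;\ 31&\sigma^{-1};\ 23\\
&13&\sigma;\ 21&1;\ 13\\
&2\oplus123&\sigma_2\sigma_1;\ 2\oplus321&f_{123};\ 2\oplus123\\\hline
4&12&\sigma;\ 41&\sigma^{-2};\ 34\\
&14&\sigma;\ 21&1;\ 14\\
&2\oplus123&\vartheta;\ 2\oplus321&\sigma_2^{-1}f_{123};\ 2\oplus134\\
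&3\oplus124&\sigma_2\sigma_1;\ 3\oplus421&f_{234}\sigma_1^{-1};\ 3\oplus234\\
&13\oplus24\oplus1234&\mu f_{234};\ 31\oplus42\oplus4321&f_{234}f_{123};\ 13\oplus24\oplus1234
\end{array}$$
To check it, here are the nontrivial cells with $P$ nonempty. Each is written $(\beta,P,\lambda_i)$, with roots denoted by their numbers, and a star marks type (c).
\begin{itemize}
\item $m=3$: $(2,1,3)$, $(3,1,2)$ for $\Xi_1$; and $(3,2,1)^*$ for $\Xi_2$.
\item $m=4$: $(2,1,4)$, $(3,1,3)$, $(4,2,4)$, $(4,31,4)^*$, $(4,1,2)$ for $\Xi_1$; and $(3,2,1)^*$, $(4,3,2)^*$ for $\Xi_2$.
\end{itemize}

On the rows consisting of a single word of length two, \eqref{flat} is (D3). On the last row for $m=3$ it reads $f_{123}=\sigma_2\sigma_1f_{321}^{-1}\sigma_2\sigma_1$. By (D1), $f_{\alpha_3}^{-1}=J^{-1}\sigma_1^{-1}f_{\alpha_1}J$. So the right side is
$$(\sigma_2\sigma_1\sigma_2^{-1}J^{-1}\sigma_1^{-1})\,f_{\alpha_1}\,(J\sigma_2^2\sigma_1),$$
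which is $f_{123}$ by \eqref{braids} with $\kappa=1$.

For $m=4$, on $2\oplus123$ the identity reads $f_{123}=\sigma_2^2\sigma_1^2f_{321}^{-1}\vartheta$. By (D4) and (D1) the right side is
$$\sigma_2^2\sigma_1^2\,\vartheta\,\sigma_2^{-1}\sigma_1^{-1}\sigma_2\,f_{123}=\sigma_2^4f_{123}=f_{123}.$$
The row $3\oplus124$ is the mirror image of this one. The last row is the last identity of (D4).

\begin{step}The braid isomorphism in arbitrary rank.\end{step}

Keep $W',\lambda,\lambda'$, and let $R'$ be the root system of $W'$. Write $v\in W$ as $v'v''$, with $v'\in W'$ and $v''$ minimal in $W'v$. Then $\Omega_\lambda(v)=\Omega_\lambda(v')$, and likewise for $\lambda'$. Put $\theta_v=\theta_{v'}$. We claim that $1_X\otimes\theta_v\otimes1_Y$ is an isomorphism $L^\lambda_X\to L_X^{\lambda'}$ in $\mathcal M$.

Compatibility with $Z\in\D_1$ is clear, so let $Z\in\D_u$. If $v\alpha_u\notin R'$, then all cells are of type (a), $(vu)'=v'$, and the sign of $wp\beta$ does not depend on $p\in W'$. So there is nothing to prove.

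Otherwise $v''u=tv''$ with $t\in W'$, and $t$ is simple by the minimality of $v''$. Then $\beta=v'\alpha_t$, and the cells for $(v,u)$ are those for $(v',t)$. If $v't>v'$, compatibility holds by the definition of $\theta$ and Step 3. If $v't<v'$, then $Y$ is a summand of $Y_0\ract Z_0$ with $Y_0\in\D_{vu}$, $Z_0\in\D_u$. The module functor axiom expresses $\gamma$ for $(Y_0\ract Z_0,Z)$ through $\gamma$ for $(Y_0,Z_0)$ and for $(Y_0,Z_0\ract Z)$. These cases have already been treated.

\begin{step}Conclusion.\end{step}

The essential image of $L^\lambda:\D_w\to\mathcal M$ consists of the summands of sums of objects $L_{X_n}\cdots L_{X_1}$. By Step 4 it does not change under a braid move, so it depends only on $w$. Call it $\C_w$, let $\C_1=\{L_X:X\in\D_1\}$, and let $\C=\bigoplus\C_w$. Then $\operatorname{ev}:\C\to\D$ is an equivalence.

Let $X\in\D_s$. If $sw>w$, then $L_X\C_w\subset\C_{sw}$. If $sw<w$, choose a reduced word beginning with $s$ and use $L_XL_{X'}\simeq L_{X\lact X'}$; this gives $L_X\C_w\subset\C_{sw}\oplus\C_w$. So $\C$ is closed under composition, and evaluating at $\uno$ gives the stated products.

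The evaluation and coevaluation of $X$ in $\D$ give morphisms in $\C$, through the summand $XX'$ of $X\lact X'$. At $\uno$, the zigzag composites equal $f_0$ times the identity. By faithfulness, $L_X$ has duals, with the evaluations rescaled by $f_0^{-1}$. This gives the squared norm. These objects and $\C_1$ generate $\C$, so $\C$ is rigid.
\end{proof}

\section{Perturbation data of twisted Lie type}\label{s3}

\subsection{The main theorem}

Let $R$ be of type $C_r$ or $B_r$, with $r\ge2$, or of type $F_4$, with $r=4$. These are the relative root systems of ${}^2A_{2r-1}$, ${}^2D_{r+1}$ and ${}^2E_6$. Let $k-1$ be the number of short simple roots, so that $k=r,2,3$, respectively. Put $q_s=q$ if $\alpha_s$ is long and $q_s=q^2$ if it is short. Extend this to $q_w$ multiplicatively along reduced words, and let $P=\sum_wq_w$. Let $\mathbf H$ be the Hecke algebra, with basis $T_w$ and $(T_s-q_s)(T_s+1)=0$.

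\begin{theorem}\label{main}
For every odd $N$ there is a pseudo-unitary fusion category $\C=\C(R,N)$, with a decomposition $\C=\bigoplus_{w\in W}\C_w$ as an abelian category, such that the following hold.

(i) $\C_1$ is pointed, with group $T$ of order $N^r(N^2+4)^{k-1}$, and $\fpd\C_w=|T|q_w$. In particular $\fpd\C=|T|P$.

(ii) $\mathbf H$ is a direct factor of the complexified Grothendieck ring of $\C$, via
$$T_w\longmapsto|T|^{-1}\sum_{X\in\operatorname{Irr}\C_w}\fpd(X)\,X .$$

(iii) For every irreducible representation $E$ of $\mathbf H$, with Schur element $c_E$, the modular category $\Zc(\C)$ has a simple object whose dimension is the generic degree $P/c_E$.
\end{theorem}

When $q$ is a prime power, the numbers in (iii) are the degrees of the constituents of the permutation character of the twisted group on its Borel subgroups \cite{GP}. The theorem is proved in Subsection \ref{proofmain}, once the datum has been constructed.

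\subsection{The graded category}

By Proposition \ref{fourier} and Lemma \ref{arith}, $\sum_{\xi}Q'(\xi)=\sqrt{|G'|}$. Also $|G'|$ is prime to $6$. Since $-1$ is a square modulo $|G'|$, the forms $Q'$ and $Q'^{-1}$ are isomorphic, so conventions for twists will not matter.

\begin{lema}\label{E}
There is an $S_k$-graded fusion category $\E$, with $\E_1$ pointed on $G'^k$, and there are objects $K'_{ij}\in\E_{(ij)}$ with isomorphisms $e_X$ as in Subsection \ref{data}, such that:

(i) $K'_{ij}K'_{ij}$ is the sum over $\xi\in G'$ of the objects with $\xi,-\xi$ in positions $i,j$. The map $\sigma$ acts by $Q'(\xi)$ on this summand. The inclusions of $\uno$ can be chosen invariant.

(ii) $\sigma^3=1$ on $K'_{ij}K'_{jl}$ for distinct $i,j,l$, and $\sigma^2=1$ for disjoint transpositions.
\end{lema}

\begin{proof}
We use the following known facts. The form $(G',Q')$ is the discriminant form of a positive definite even lattice \cite{Ni}. Its rank is divisible by $8$, by Milgram's formula, and after adding copies of $E_8$ we may assume it is divisible by $24$. The lattice gives a completely rational conformal net $\mathcal A$, whose sectors form the group $G'$ with twists $Q'$ \cite{DX}.

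The $S_k$-twisted representations of $\mathcal A^{\otimes k}$ form a unitary braided $S_k$-crossed fusion category $\E$, whose equivariantization is the representation category of the orbifold \cite{Mu}. The irreducible representations of $\mathcal A^{\otimes j}$ twisted by a $j$-cycle are indexed by $a\in G'$, and have dimension $|G'|^{(j-1)/2}$. Their conformal weights are $h_a/j+\mathsf c(j^2-1)/24j$ modulo $\Z/j$, where $\mathsf c$ is the rank of the lattice \cite{LX,KLX}. So their twists satisfy $\theta^j=Q'(a)$ \cite{GL}.

First let $k=2$. As $|G'|$ is odd, there is a self-dual simple twisted object $K'$. The crossed braiding shows that it is fixed by all $(\xi,-\xi)$. By dimensions it generates a Tambara-Yamagami category on these objects. It has two equivariant structures, with opposite twists $\pm\theta$; choose one.

The self-braiding $\sigma$ of such an object is a scalar $\sigma(0)$ times a quadratic function of $\xi$ \cite[Section 4]{GNN}. The balancing axiom gives $\sigma(\xi)^2=Q'(\xi)^2\theta^{-2}$. Since $|G'|$ is odd, $\sigma(\xi)=\sigma(0)Q'(\xi)$. Taking the trace gives $\theta=\sigma(0)$, so $\theta^4=1$. But $\theta^2$ has odd order, so $\theta=\pm1$. Choose the structure with $\theta=1$. Duality preserves twists, so this equivariant object is self-dual. This proves (i) for $k=2$.

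In general, let $K'_{12}$ be $K'$ on the first two tensor factors and the vacuum on the others. It is equivariant under $S_2\times S_{k-2}$, the second factor acting trivially. Inducing to $S_k$ gives an equivariant object $\bigoplus K'_{ij}$, and the crossed braiding gives $e$. Then (i) holds. Objects living on disjoint tensor factors braid trivially, which gives $\sigma^2=1$.

The object $K'_{12}K'_{23}$ is simple, by its dimension. So $\sigma^3$ is a scalar $\kappa$ on it, and by equivariance the same scalar occurs for all such pairs. By balancing, $\kappa^2=\sigma^6$ is the cube of a twist in the sector of a $3$-cycle. So the order of $\kappa^2$ divides $|G'|$. On the other hand, \eqref{braids} gives
$$J^2=(\kappa\,\sigma_1^{-1}\sigma_2^2\sigma_1\sigma_2^{-1})(\kappa^2\sigma_2\sigma_1^{-1}\sigma_2^{-2})=\kappa^3\sigma_1^{-1}$$
on $K'_{12}K'_{12}K'_{23}$. Both $J^2$ and $\sigma_1$ fix the inclusion of $\uno\otimes K'_{23}$. Hence $\kappa^3=1$, and so $\kappa=1$.
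\end{proof}

Let $\Lambda$ be the coroot lattice and $\Gamma=(\Lambda/N\Lambda)\rtimes W$. For $a\in\Z/N$ let $[\alpha,a]=(a\alpha^\vee,s_\alpha)=[-\alpha,-a]$. Let $K^0_\alpha\in\operatorname{Vec}_\Gamma$ be the span of these $N$ affine reflections, with $e$ given by conjugation. Then
\begin{equation}\label{hurwitz}
\sigma\big([\alpha,a],[\beta,b]\big)=\big([s_\alpha\beta,\ b-\beta(\alpha^\vee)a],\ [\alpha,a]\big).
\end{equation}
Let $W\to S_k$, $w\mapsto\bar w$, send the long simple reflections to $1$ and the short ones to the adjacent transpositions. In $\operatorname{Vec}_\Gamma\boxtimes\E$ put
$$K_\alpha=K^0_\alpha\boxtimes\uno\quad(\alpha\text{ long}),\qquad K_\alpha=K^0_\alpha\boxtimes K'_{\bar s_\alpha}\quad(\alpha\text{ short}).$$
Let $\D$ be the fusion subcategory that they generate. It is graded by $W$. Using $\sigma$, one sees that it is generated by the $K_s$, and that these satisfy the braid relations up to isomorphism. Therefore $\D_1$ is pointed, and its group is generated by the summands of the $K_sK_s$. It is
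$$T=\Lambda/N\Lambda\times\{(\xi_i)\in G'^k:\textstyle\sum\xi_i=0\}.$$

\subsection{The datum}

Identify $G_1$ with $\widehat{\Z/N}\times\Z/N$. Let $l$ be a linear form on a free $\Z/N$-module, and $\mathbf v$ a vector with $l(\mathbf v)=0$. On the vector space spanned by the module, define the charge $x=\{l,\mathbf v\}$ by
$$\langle(\chi,j),x\rangle_1=\chi(l)\cdot(\text{translation by }j\mathbf v).$$
Then $Q_1(x)$ is the transvection $a\mapsto a+l(a)\mathbf v$. Two charges $x=\{l,\mathbf v\}$ and $y=\{l',\mathbf v'\}$ satisfy \eqref{heis} if $l(\mathbf v')=1=-l'(\mathbf v)$.

On the basis $([\alpha,a],[\alpha,b])$ of $K^0_\alpha K^0_\alpha$ put
$$x_\alpha=\{a-b,(1,1)\}\quad(\alpha\text{ long}),\qquad x_\alpha=\{a-b,(\tfrac12,\tfrac12)\}\quad(\alpha\text{ short}).$$
These charges are invariant, and $x_{-\alpha}=-x_\alpha$. For short $\alpha$ we add the label $\xi$ of Lemma \ref{E}, obtaining a charge with values in $G_2$. The label is defined up to sign, and we take opposite signs for $\alpha$ and $-\alpha$.

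In both cases $\sigma=Q(x_\alpha)$ on $K_\alpha K_\alpha$, with $Q=Q_1$ or $Q_2$. The part of charge zero is $\uno$. Its inclusion $\cup$ is $\sum_a([\alpha,a],[\alpha,a])$, tensored for short $\alpha$ with the inclusion of Lemma \ref{E}. Let $\cap$ be the corresponding projection. Define $f_\alpha$ by \eqref{fmat}, with $\eps=q$ for long roots and $\eps=q^2$ for short roots. By Lemma \ref{arith} (iii), the sign of $\xi$ does not affect $f_\alpha$. So the $f_\alpha$ are invariant.

\begin{prop}\label{isdatum}
$(K,e,f)$ is a perturbation datum.
\end{prop}

\begin{proof}
(D1) follows from $\ph(-x)/Q(x)=\bph(x)$.

(D2). On $K_\alpha K_\alpha K_\alpha$ let $x$ be the charge $x_\alpha$ of the first two factors, and $y$ the charge $x_{-\alpha}$ of the last two. By invariance, $\sigma_2\sigma_1$ carries $y$ to $x$ and $\cup_y$ to $\cup_x$. We check \eqref{heis}. In $\operatorname{Vec}_\Gamma$ it follows from the criterion above. In $\E$, the Tambara-Yamagami associator shows that conjugation by $\langle g,x\rangle$ translates $y$ by $\iota g$, for some automorphism $\iota$ of $G'$. The identity $Q(y)^{-1}\langle g,x\rangle Q(y)=Q(x)\langle g,y\rangle Q(x)^{-1}$ then forces $\iota=1$.

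Hence $K_\alpha K_\alpha K_\alpha\simeq\mathcal V\otimes K_\alpha$, with $\cup_y,\cap_y$ as in Subsection \ref{model}. Moreover
$$\cap_y\cup_x=\cap_yQ(x)\cup_y=|G|^{-1}\textstyle\sum Q=\delta^{-1},$$
so $\cup_x,\cap_x$ are also as there. Thus (D2) is Proposition \ref{polygons} (i).

(D3). In $\operatorname{Vec}_\Gamma$ this holds because $([\alpha_s,a][\alpha_t,b])^m=1$. In $\E$ it is Lemma \ref{E} (ii) if both roots are short, and trivial otherwise.

(D4). Number the roots so that $\alpha_1,\alpha_3$ are short, $\alpha_2=\alpha_1+\alpha_3$ and $\alpha_4=\alpha_3-\alpha_1$. In $\E$ the letters $1,3$ are the same object $K'$, and $2,4$ are trivial. We work on the summand $\xi$ of $K'K'$, where $\sigma=\omega=Q'(\xi)$. Summands in which the letters $1,3$ are absent belong to $\xi=0$.

In $\operatorname{Vec}_\Gamma$, denote the label of the letter $i$ by $a_i$, in any word, and put
$$u=a_1-a_2+a_3,\qquad v=a_2-2a_3+a_4 .$$
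By \eqref{hurwitz}, $f_{123}$ and $f_{321}$ use the form $u$, with the translations $\pm\frac12(1,0,-1,0)$ of $(a_1,\dots,a_4)$. Similarly $f_{234}$ and $f_{432}$ use the form $v$, with the translations $\pm(0,1,0,-1)$. The upper sign goes with the increasing word. In each case $\cup$ is a sum of basis vectors on which the form vanishes.

On the word $123$, the map $\vartheta$ fixes $a_1,a_3$ and replaces $a_2$ by $2a_1+2a_3-a_2$. On $432$ it fixes $a_2,a_4$ and replaces $a_3$ by $a_2+a_4-a_3$. So in both cases it changes the sign of the charge and preserves $\cup$. In $\E$ it is the scalar $\omega$ or $1$. This gives the first two identities of (D4).

For the third, fix a degree in $\Gamma$. As $N$ is odd, the words $13$ and $24$ contribute one line each, $\ell$ and $\ell'$, and $(u,v)$ are coordinates on the basis of $1234$. The charges of $f_{234}$ and $f_{123}$ are
$$x=\{v,(-1,0)\},\qquad y=\{u,(0,1)\}.$$
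They satisfy \eqref{heis}, and $\cap_y\cup_x=1/N$. So we are in the setting of Subsection \ref{model}, with $f_{234}=f^\ell_x$, $f_{123}=f_y^p$, and
$$z_1=\{u+v,(-1,1)\},\qquad z_2=\{2u+v,(-1,2)\}.$$
By \eqref{hurwitz}, $\mu$ acts by $(u,v)\mapsto(-u-v,v)$ and $\mu'$ by $(u,v)\mapsto(u,-2u-v)$. It follows that $\mu^{-1}f_{321}\mu=f^p_{-z_1}$. Taking $\E$ into account, $\mu'\mu$ is $\omega\,Q(z_1)^2Q(x)$ on $\mathcal V$, $\omega^2$ on $\ell$ and $1$ on $\ell'$. By (D1),
$$\mu'f_{432}^{-1}f_{321}^{-1}\mu=\mu'\mu\cdot Q(x)^{-1}f^\ell_{-x}\cdot\big(\omega\,Q(z_1)^2\big)^{-1}f^p_{z_1},$$
where the factors involving $Q$ act on $\mathcal V$ only. Conjugation by the permutation $Q(z_1)^2$ carries $-x$ to $z_2$ and $\cup_x$ to $\cup_{z_2}$. So the last expression equals $Df^\ell_{z_2}D\,f^p_{z_1}$, and the identity to be proved is Proposition \ref{polygons} (ii).
\end{proof}

\subsection{Frobenius-Perron dimensions}\label{proofmain}

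\begin{proof}[Proof of Theorem \ref{main}]
Let $\C$ be given by Theorem \ref{glue} and Proposition \ref{isdatum}. Write $d$ for the Frobenius-Perron dimension in $\D$, and put $\nu_w=\sqrt{q_w}$. Then $d(K_s)=\nu_s-\nu_s^{-1}$.

Let $r_w=|T|^{-1}\sum_{X\in\operatorname{Irr}\D_w}d(X)X$. In the Grothendieck ring of $\D$ we have $Xr_w=d(X)r_{vw}$ for $X\in\D_v$. So in that of $\C$, the element $r_1$ is a central idempotent, and the ideal that it generates has basis $(r_w)$. Moreover
$$r_s*r_w=r_{sw}+[sw<w]\,(\nu_s-\nu_s^{-1})\,r_w .$$
Thus $T_w\mapsto\nu_wr_w$ identifies $\mathbf H$ with this ideal. The character $T_w\mapsto q_w$ takes the positive value $\nu_wd(X)$ on a simple object $X\in\C_w$, so it is $\fpd$. This proves (i) and (ii).

For simple $X\in\C_s$ we have $|X|^2=d(X)^2/q_s$, where $d(X)^2\in\Z$. Replace $\C$ by its conjugate under an automorphism of $\CC$ sending $q$ to $q^{-1}$. Then $|X|^2=\fpd(X)^2$ for these generators. In the spherical double cover of $\C$ \cite{ENO}, a simple object lying over $Y$ has dimension $\pm|Y|$, and $|Y|\le\fpd Y$. The triangle inequality, applied to a product of generators, shows that equality holds for every simple $Y$. So $\C$ is pseudo-unitary.

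The coefficient of $\uno$ restricts to $|T|^{-1}$ times the standard trace of $\mathbf H$. Hence the formal codegree of $E$ is $|T|c_E$. By \cite[Theorem 2.13]{Os}, the center has a simple object of dimension $\dim\C$ divided by this codegree. This is (iii).
\end{proof}

\subsection{Morita equivalence}

Call a fusion category \emph{quadratic} if its invertible objects act transitively on the non-invertible simple objects. Near-group and Haagerup-Izumi categories are quadratic.

\begin{prop}
(i) For every fusion subcategory $\mathcal B$ of $\Zc(\C)$, either $\mathcal B$ or its centralizer is integral. Hence $\C$ is not Morita equivalent to a braided fusion category, nor to a Deligne product of two non-integral fusion categories.

(ii) If $r\ge3$, then $\C$ is not Morita equivalent to a quadratic category.
\end{prop}

\begin{proof}
(i) Suppose $\mathcal B$ is not integral, and let $\C'$ be its image in $\C$. Let $I$ be the set of $s$ such that $\C'$ meets $\C_s$. If $X\in\C'\cap\C_w$ is simple and $sw<w$, then $X\subset Y*X$ for some simple $Y\in\C_s$. So $Y\subset X*X^\vee$ lies in $\C'$, and $\C'$ meets $\C_{sw}$. By induction, $\C'$ meets $\C_w$ exactly for $w\in W_I$, and $I\ne\emptyset$.

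Some object of $\mathcal B$ has components in all these degrees, and it commutes with $\C_t$. So $tW_I=W_It$ for $t\notin I$. As $R$ is irreducible, $I$ contains every simple reflection. For $Y\in\C'\cap\C_s$ we have $Y*Y^\vee\supset YK_sY^\vee\supset K_s$. Hence $\C'=\C$ and $\fpd\mathcal B\ge\fpd\C$.

If the centralizer were also non-integral, the same would hold for it. The product of the two dimensions is $(\fpd\C)^2$, so $\mathcal B\simeq\C$. This is impossible, since $\mathbf H$ is not commutative. For the consequences, note that $\fpd\C$ is irrational, and that a braided category and its reverse centralize each other in their center.

(ii) Consider a quadratic category of irrational dimension with $h$ invertible objects. Its non-invertible simple objects have a dimension $d$ with $d^2=h_0+md$, where $h_0$ is the order of a stabilizer and $m\in\Z$. So its dimension is $h(1+\lambda)$, where $\lambda=d^2/h_0$ has Galois conjugate $\lambda^{-1}$.

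Let $q^M=q_{w_0}$, so that $M=r(2r-1)$, $r(r+1)$ or $36$. Then $P$ divided by its conjugate is $q^M$. Equality of the dimensions would thus give $\lambda=q^M$ and
$$h(1+q^M)=|T|P .$$
Now $P$ is a product of cyclotomic polynomials in $q$ of index less than $2M$, and $|T|$ divides a power of $q^2-1$. So it suffices to find a prime of $\Oc$ modulo which $q$ has order $2M$. Let $n=M$ if $M$ is odd, and $n=2M$ otherwise. Then $n$ is composite and $n>12$. By Carmichael's theorem \cite{Ca}, the $n$th term of the Lucas sequence with roots $\eta,-\eta^{-1}$ has a primitive prime divisor. Modulo a prime above it, $-q$ has order $n$, and hence $q$ has order $2M$.
\end{proof}

\section{Examples}\label{s4}

Let $N=1$, so that $\eta$ is the golden ratio. Then $G_1$ is trivial and $G'=\Z/5$, with $Q'(\xi)=\ee(\xi^2/5)$. Corollary \ref{sums} gives $\ph_2(\xi)=\eta+Q'(\xi)^2$, which is a tenth root of unity for $\xi\neq0$. A long simple root contributes a Fibonacci object $X$. A short one contributes a near-group object $Y$:
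$$X*X\simeq\uno\oplus X,\qquad Y*Y\simeq\bigoplus_{\xi\in\Z/5}\xi\ \oplus\ 5Y .$$

\subsection{Type ${}^2A_3$}

The category $\C(B_2,1)$ is generated by such objects, subject to
$$X*Y*X*Y\simeq Y*X*Y*X .$$
By \cite{Li,HL}, two Fibonacci objects cannot have Coxeter exponent $4$. The category has $24$ simple objects. There are five of each of the dimensions $1,\eta,\eta^5,\eta^6$, and four more, of dimensions $\sqrt5\eta^2$, $\sqrt5\eta^3$, $\sqrt5\eta^3$, $\sqrt5\eta^4$. Its dimension is
$$5(1+q)(1+q^2)(1+q^3)=150\,\eta^6 .$$
Its center has simple objects of dimensions
$$1,\quad q(q^2-q+1),\quad q^2(q^2+1),\quad q^3(q^2-q+1),\quad q^6,$$
the unipotent degrees of $SU_4(q)$.

\subsection{Type ${}^2E_6$}

The category $\C(F_4,1)$ has $T=(\Z/5)^2$. The component $\C_w$ has $25$, $5$ or $1$ simple objects, according to whether $\bar w\in S_3$ has order $1$, $2$ or $3$. So there are $192\cdot(25+15+2)=8064$ simple objects in all.

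\end{document}
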